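# Snowflake recursions, deterministic time, and isodiametric spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** The isodiametric function of a finitely presented group bounds the diameter of van Kampen diagrams in terms of their perimeter. We show that it is the geometric counterpart of the logarithm of deterministic time. First, a finitely generated group embeds in a finitely presented group with isodiametric function at most $f$ if and only if its word problem is accepted in deterministic time exponential in $f$. In particular, the subgroups of groups with polynomial isodiametric function are those with word problem in EXPTIME. Next, we determine all isodiametric functions: up to equivalence, they are the logarithms of the time functions of deterministic Turing machines. This gives an exact description of the exponents $\alpha$ for which $x^\alpha$ is an isodiametric function. The proofs run a substitution, resembling the snowflake substitution of Brady, Bridson, Forester and Shankar, on the space-time diagram of a machine.

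## Introduction

A word $w$ that is trivial in a finitely presented group is freely equal to a product of conjugates $uru^{-1}$ of defining relators and their inverses. The Dehn function measures how many factors are needed. The *isodiametric function* $\operatorname{IDiam}$, introduced by Gersten [Ge2], measures how long the conjugators $u$ must be. Equivalently, it measures the intrinsic diameter of van Kampen diagrams. This article answers two questions about it. Which groups embed in a group whose isodiametric function satisfies a given bound? Which functions are isodiametric functions?

For other filling functions, the first question has led to refinements of Higman's embedding theorem. Birget, Olshanskii, Rips and Sapir [BORS] proved that a finitely generated group has word problem in NP if and only if it embeds in a finitely presented group with polynomial Dehn function. Wagner [Wa] has since improved the bounds. Olshanskii [Ol1] obtained a similar description of PSPACE using space functions.

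For diameter, a necessary condition is known. The ideas behind the double exponential inequality of Cohen [Co] and Gersten [Ge1] solve the word problem in deterministic time exponential in $\operatorname{IDiam}$; see Birget [Bi]. In the other direction, [BORS] gives an overgroup whose isodiametric function is bounded by a polynomial in the running time. We close the exponential gap between these bounds.

For a deterministic Turing machine $M$, let $T_M(n)$ be the greatest length of an accepting computation on an input of length at most $n$, or $1$ if there is none. The machine need not halt on other inputs.

**Theorem A.** *Let $\Lambda$ be a finitely generated group and $f$ a non-decreasing function. Then $\Lambda$ embeds in a finitely presented group $G$ with $\operatorname{IDiam}_G\preccurlyeq f$ if and only if the words that are trivial in $\Lambda$ form the language accepted by a deterministic machine $M$ with $\log T_M\preccurlyeq f$. The embedding can be chosen to be undistorted.*

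Here $\preccurlyeq$ is the usual ordering of filling functions, recalled in Section 2. There is no polynomial loss in Theorem A, and $f$ need not be superadditive or computable.

**Corollary B.** *A finitely generated group embeds in a finitely presented group with linear isodiametric function if and only if its word problem is solvable in time $2^{O(n)}$. It embeds in one with polynomially bounded isodiametric function if and only if its word problem is in* EXPTIME. *Some finitely presented group with linear isodiametric function has* EXPTIME-*complete word problem.*

We turn to the second question. For Dehn functions, the snowflake groups of Brady–Bridson [BB] and Brady–Bridson–Forester–Shankar [BBFS] give dense sets of exponents, including all rationals greater than $2$. Sapir–Birget–Rips [SBR] and Olshanskii [Ol2] give nearly complete descriptions in terms of Turing machines.

Less has been established for diameter. Bridson [Br] realised the functions $x^m$ for integers $m$. The groups of [SBR] realise $T^{3/4}$ for suitable time functions $T\succcurlyeq x^4$, and hence $x^{3\alpha/4}$ for those $\alpha\ge4$ whose first $m$ digits are computable in time $2^{2^m}$. Dani and Riley [DR] recently used these groups in their study of distortion in hyperbolic groups. Our second theorem gives a complete answer.

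**Theorem C.** *A non-decreasing function is equivalent to the isodiametric function of a finitely presented group if and only if it is equivalent to $\log T_M$ for some deterministic Turing machine $M$.*

Define the *isodiametric spectrum* by
$$\mathrm{ID}=\{\alpha\in[1,\infty)\mid x^\alpha\text{ is equivalent to an isodiametric function}\}.$$

**Corollary D.** *A real number $\alpha\ge1$ belongs to $\mathrm{ID}$ if and only if a rational number within $2^{-m}$ of $\alpha$ can be computed from $m$ in time $2^{2^{O(2^m)}}$. In particular, $\mathrm{ID}$ contains every algebraic number in $[1,\infty)$.*

By Bridson–Riley [BR], Theorem C and Corollary D also describe the intrinsic diameter functions of universal covers of closed Riemannian manifolds.

The construction resembles that of [BBFS], although no theorem of that paper is needed. Three ideas are borrowed: Higman's rope trick [Hi]; computation by words over a finite simple group, due to Maurer–Rhodes [MR] and familiar from Barrington's theorem [Ba]; and diagonalisation against time-bounded machines [HS].

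Section 1 outlines the construction, and Section 2 sets up a calculus for diameters. Section 3 gives a version of the rope trick that controls them. In Section 4 we encode a machine in a group, and in Section 5 we analyse that group by a snowflake recursion. Theorem A is proved in Section 6, and the remaining results in Section 7.

## 1. An outline of the basic construction

A snowflake group $G_{r,P}$ of [BBFS] is built from a directed graph. Each vertex carries an element $c$. A power of $c$ can be rewritten as a product, over the outgoing edges, of conjugates of powers of the elements at neighbouring vertices. Iterating this substitution produces diagrams whose pieces are arranged in a tree. The conjugators gain a letter with each generation.

We use a similar mechanism with a different graph. Its vertices are the cells $h$ of the space-time diagram of a machine, and its edges lead from a cell to the cells that determine it. Each cell carries a word $W(h)$, which represents the contents of the cell as an element of a finite simple group $A$. The substitution has the form
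$$W(h)\ \longrightarrow\ \omega\bigl(W(h_1),\dots,W(h_k)\bigr),$$
where $\omega$ is a word with constants in $A$ that expresses the transition function. A computation of length $T$ yields a tree-like diagram with $T$ generations.

Two features keep the diameter of this diagram of order $\log T$. First, cells are addressed by distorted cyclic subgroups, so that $W(h)$ has logarithmic length. We use the most distorted member of the snowflake family, $G_{2,(1)}=BS(1,2)$. Second, the conjugators that occur in the substitution evaluate in $A$. Every generation is therefore attached to the same finite set of vertices, and depth costs no diameter at all.

There are infinitely many substitutions, one for each cell. We derive them from finitely many families of commutation relations, which the rope trick imposes at linear cost. A second use of the rope trick turns an accepting cell into a relation of $\Lambda$.

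## 2. Preliminaries

We write $f\preccurlyeq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$ and all $n$. Two functions are *equivalent*, written $f\simeq g$, if each is $\preccurlyeq$ the other. The symbol $O(n)$ denotes a quantity bounded by $C(n+1)$. For non-decreasing $f$ with $f(n)\ge n$, the symbol $O_f(n)$ denotes a quantity bounded by $Cf(Cn+C)$. Constants may depend on the groups and machines, but never on the words considered. Logarithms are to base $2$, and $[u,v]=uvu^{-1}v^{-1}$.

### Radius

Let $G$ be generated by a finite set $X$. A word is *null* if it represents $1$. A *relator system* is a set of null words $r$, each with a *weight* $\operatorname{wt}(r)\ge1$. Let $N_d$ be the subgroup of the free group $F(X)$ generated by the elements $uru^{-1}$ with $|u|+\operatorname{wt}(r)\le d$. The *radius* of a word $w$ is the least $d$ with $w\in N_d$. If every null word has finite radius, then the system presents $G$.

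For a finite presentation we give each relator weight $1$, and $\operatorname{IDiam}(n)$ is the greatest radius of a null word of length at most $n$. Up to equivalence, this agrees with the definition by diagrams and is independent of the presentation [BR].

Write $u\sim_d v$ if $uv^{-1}\in N_d$. This is an equivalence relation, and
$$u\sim_d v\quad\Longrightarrow\quad puq\sim_{d+|p|}pvq, \tag{2.1}$$
where $|p|$ is the reduced length. Thus a chain of rewritings costs the maximum of the costs of its steps, however long it is, and multiplication on the right costs nothing.

It follows at once that direct products of groups with linear isodiametric function have linear isodiametric function. The same holds for free products, since a non-empty null word has a null syllable that can be deleted.

### HNN extensions

We use Britton's lemma and the normal form theorem as in [LS, Chapter IV].

**Lemma 2.1.** *Let $G$ be an HNN extension of $B=\langle X\rangle$ with stable letter $s$, where $s$ conjugates $J\le B$ into $B$. Fix a relator system for $G$, and suppose that:*

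1. *$B$ is undistorted in $G$;*
2. *null words in $X$ of length $n$ have radius $O_f(n)$;*
3. *for each $\beta\in J$ there are words $u,u'$ in $X$ of length $O(|\beta|)$, with $u$ representing $\beta$, such that $sus^{-1}\sim_{O_f(|\beta|)}u'$.*

*Then null words of $G$ of length $n$ have radius $O_f(n)$.*

*Proof.* Let $w$ be null of length $n$. As long as $s$ occurs, choose a pinch $s^{\pm1}vs^{\mp1}$ and replace it by a geodesic word in $X$. Each intermediate word arises from $w$ by replacing disjoint subwords with geodesic words in $X$. It therefore has length $O(n)$, by (1).

By (2), the interior $v$ of a pinch can be respelled as the appropriate word $u$ or $u'$. By (3) the pinch can then be removed, and by (2) the result can be made geodesic. Each step costs $O_f(n)$, by (2.1). We end with a null word in $X$, to which (2) applies. ∎

Call a finitely generated subgroup $J\le B$ *linearly connected* if each $j\in J$ is joined to $1$ by a path in a fixed Cayley graph of $J$ whose vertices have length $O(|j|_B)$ in $B$. Undistorted subgroups have this property.

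**Lemma 2.2.** *If $B$ is finitely presented with linear isodiametric function and $J\le B$ is linearly connected, then $\langle B,t\mid[t,J]\rangle$ is finitely presented with linear isodiametric function.*

*Proof.* The base $B$ is a retract, so only condition (3) of Lemma 2.1 needs proof. Given $j\in J$, let $\sigma_0,\sigma_1,\dots$ be geodesic words for the vertices of a path as above, and let $g$ be the word for the generator of $J$ on its $k$th edge. Suppose that $t\sigma_k\sim_d\sigma_kt$, where $d$ is a sufficiently large multiple of $|j|+1$. Then
$$t\sigma_{k+1}\sim_d t\sigma_kg\sim_d\sigma_ktg\sim_d\sigma_kgt\sim_d\sigma_{k+1}t .$$
The same $d$ therefore works for all $k$. ∎

**Lemma 2.3.** *Let $B$ be finitely generated, let $J\le B_1,B_2\le B$, and let $K=\langle B,t\mid[t,J]\rangle$. Then $\langle B_1,tB_2t^{-1}\rangle\cong B_1*_JB_2$. Each element $l$ of this subgroup can be written $p_0(tp_1t^{-1})p_2(tp_3t^{-1})\cdots$, with the $p_i$ alternately in $B_1$ and $B_2$ and $\sum|p_i|_B\le|l|_K$.*

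*Proof.* A reduced expression in the amalgam maps to an expression without pinches, which proves the first assertion. A geodesic word for $l$ also has no pinches. By the normal form theorem, the two expressions have the same sequence of letters $t^{\pm1}$, and corresponding coefficients lie in the same $(J,J)$ double coset. Since $J\le B_1\cap B_2$, the coefficients of the geodesic serve as the $p_i$. ∎

### Deterministic time

Polynomial changes in running time do not affect the equivalence class of $\log T_M$, so the model of machine is immaterial. The next lemma is the known half of Theorem A; compare [Bi].

**Lemma 2.4.** *The null words of a finitely presented group $G$ form the language accepted by a deterministic machine $M$ with $\log T_M\simeq\operatorname{IDiam}_G$.*

*Proof.* On input $w$, carry out stages $d=1,2,\dots$. At stage $d$, idle for $2^d$ steps, list the $2^{O(d)}$ generators of $N_d$, and accept if $w\in N_d$. Membership is decided in time polynomial in the total length of $w$ and the list, by Stallings folding [St]. A null word of radius $d$ is accepted in time between $2^d$ and $2^{O(|w|+d)}$. ∎

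## 3. Shallow groups and the rope trick

Call a finitely generated group *shallow* if it is an undistorted subgroup of a finitely presented group with linear isodiametric function. This class is closed under free products and under passage to undistorted finitely generated subgroups.

Let $K$ be finitely presented with linear isodiametric function, and let $L\le K$ be undistorted, with a finite generating set $S$ contained in that of $K$. Let $\varphi\colon L\to\Gamma$ be a homomorphism to a finitely generated group, specified by a word $\varphi(x)$ for each $x\in S$. Define
$$G(K,\varphi)=\langle\,K\times\Gamma,\ s\mid sls^{-1}=l\,\varphi(l)\ \ (l\in L)\,\rangle .$$
Its *basic relators* are the relators of $K$, the commutators of generators of $K$ with generators of $\Gamma$, and the relations $sxs^{-1}=x\varphi(x)$ for $x\in S$. There are finitely many. For every word $u$ in $S$ they give
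$$sus^{-1}\sim_{O(|u|)}u\,\varphi(u). \tag{3.1}$$

**Lemma 3.1.** *The group $\Gamma$ is undistorted in $G(K,\varphi)$. Suppose that a relator system contains the basic relators, and that null words of $\Gamma$ of length $n$ have radius $O_f(n)$. Then so do all null words of $G(K,\varphi)$ of length $n$.*

*Proof.* Put $B=K\times\Gamma$. A word representing an element of $B$ traces a loop in the Bass–Serre tree. It is therefore a concatenation of letters of $B$ and subwords $w'$ that represent elements $l$ or $l\varphi(l)$ with $l\in L$.

Killing $\Gamma$ and $s$ defines a retraction to $K$ that sends $w'$ to $l$. Hence $|l|_K\le|w'|$. Since $L$ is undistorted, both $l$ and $\varphi(l)$ have length $O(|w'|)$. Thus $B$ is undistorted, and so is $\Gamma$.

Condition (2) of Lemma 2.1 follows by sorting the letters of $K$ from those of $\Gamma$. Condition (3) follows from (3.1). ∎

A *scheme* for a finitely generated group $\Gamma$ consists of a finite set $R_0$ of null words and finitely many homomorphisms $\varphi_i\colon L_i\to\Gamma$ from shallow groups, specified by words on generators. Its relator system consists of $R_0$, with weight $1$, and the words $\varphi_i(\ell)$, with weight $|\ell|$, where $\ell$ is a non-empty null word of $L_i$.

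**Proposition 3.2 (Rope trick).** *Suppose that $\Gamma$ has a scheme in which null words of length $n$ have radius $O_f(n)$. Then $\Gamma$ is an undistorted subgroup of a finitely presented group $G$ with $\operatorname{IDiam}_G\preccurlyeq f$.*

*Proof.* The free product $L$ of the $L_i$ is shallow. Choose an ambient group $K$ for it, combine the $\varphi_i$ into $\varphi\colon L\to\Gamma$, and put $G=G(K,\varphi)$. Consider the finite system consisting of the basic relators and $R_0$.

If $\ell$ is null in $L_i$, then $\ell\sim_{O(|\ell|)}1$ in $K$. By (3.1), $\varphi(\ell)\sim_{O(|\ell|)}1$. Thus each relator of the scheme has radius linear in its weight. By (2.1), null words of $\Gamma$ of length $n$ have radius $O_f(n)$ in the finite system. Now apply Lemma 3.1. ∎

The next lemma supplies the groups $L_i$.

**Lemma 3.3.** *Let $Q$ be finitely presented with linear isodiametric function, and let $J\le Q$ be linearly connected. Then*
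$$L(J,k)=\langle\,Q,\ \xi_1,\dots,\xi_k,\ \eta_1,\dots,\eta_k\mid[h\xi_ih^{-1},\eta_j]=1\ \ (h\in J,\ 1\le i,j\le k)\,\rangle$$
*is shallow.*

*Proof.* Let $B=(Q*F(\xi))\times(Q*F(\eta))$, with $Q$ embedded diagonally. By Lemma 2.2, $K=\langle B,t\mid[t,J]\rangle$ has linear isodiametric function.

Let $B_1\le B$ be generated by $J$, the $\xi_i$ and the $\eta_i$. It is the semidirect product of $J$ with the direct product of two free groups, whose bases are the $J$-conjugates of the $\xi_i$ and of the $\eta_i$. Hence $L(J,k)=B_1*_JQ$, and Lemma 2.3 identifies this group with $\langle B_1,tQt^{-1}\rangle\le K$.

By the length estimate in Lemma 2.3, it remains to show that each $p=(p',p'')\in B_1$ has length $O(|p|_B)$ in $L(J,k)$. Both coordinates of $p$ project to the same element $j\in J$. The $Q$-syllables of a geodesic word for $p'\in J*F(\xi)$ represent elements of $J$, which commute with $t$. Read in $L(J,k)$, this word therefore represents $(p',j)$. The same applies to $(j,p'')$, and $p=(p',j)\,j^{-1}\,(j,p'')$. ∎

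## 4. Tracks and the group $\Gamma_0$

In Sections 4–6, $F$ is the free group on a finite generating set of $\Lambda$, and $M$ is a deterministic machine accepting the null words of $\Lambda$. We may assume that $M$ has a single two-way infinite tape.

### The address group

Let $H=\langle c,\tau\mid\tau c\tau^{-1}=c^2\rangle=\mathbb Z[1/2]\rtimes\mathbb Z$. This group is asynchronously combable, so it has linear isodiametric function; see [Ri, Chapter 2]. We also need two standard facts.

- The length of $c^i$ is comparable to $\log(2+|i|)$.
- Each $h\in H$ can be written $\tau^kc^i\tau^l$, with $i$ odd or zero and $|k|+|l|+\log(2+|i|)=O(|h|)$. The integer $i$ is determined by $h$.

Put $Q=F\times H\times H$, and write $(v,i,j)$ for the element $(v,c^i,c^j)$. Let $D=\langle\tau_1,\tau_2\rangle$ be generated by the two copies of $\tau$. The $(D,D)$ double cosets are represented uniquely by the elements $(v,i,j)$ with each of $i,j$ odd or zero.

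A subgroup $J_0\times J_1\times J_2\le Q$ is *standard* if $J_0\in\{1,F\}$ and $J_1,J_2\in\{1,\langle c^2\rangle,H\}$. Standard subgroups are linearly connected.

We write $g_h=hgh^{-1}$ for $h\in Q$. Elements of $Q$ occurring in words are spelled geodesically. Our relator systems will allow any other spelling of length $n$ to be substituted at cost $O(n)$, and we do this without comment.

### Tracks

Choose a finite non-abelian simple group $A$ large enough that the tape symbols of $M$ and the pairs (state, symbol) can be identified with distinct elements of $A$. The blank is identified with $1$. Fix $\varepsilon\in A\setminus\{1\}$.

A *track* is a function $Q\to A$ that is constant on $(D,D)$ double cosets. We use the following finite set of tracks, defined at $(v,i,j)$ with $i,j$ odd or zero. The squares of the tape are numbered by the odd integers.

- For each $\alpha\in A$, the constant track $\alpha$.
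- $\mathsf{Sg}_1$ is $\varepsilon$ if $i\ge0$ and $1$ otherwise. The track $\mathsf{Sg}_2$ is defined in the same way using $j$.
- $\mathsf{In}$ is the $k$th letter of the reduced word $v^{-1}$ if $i=2k-1$ with $1\le k\le|v|$. Otherwise it is blank.
- $\mathsf{Top}(v,i,j)=\mathsf{In}(v,1,0)$.
- $\mathsf{Cf}$ records the computation on input $v^{-1}$, written on the squares $1,3,\dots$, with the head starting on square $1$. If $i$ is odd and $j=2k+1>0$, its value is the content of square $i$ after $k$ steps, including the state if the head is there. Otherwise it is blank. A halted configuration stays unchanged.
- $\mathsf{Acc}$ is $1$ if $\mathsf{Cf}$ displays the accepting state, and $\varepsilon$ otherwise.

The two sign tracks are given by the same formulas at even $i$ and $j$.

### Laws

A *law* consists of a standard subgroup $J$, tracks $\theta_1,\dots,\theta_k$, elements $g_1,\dots,g_k\in Q$, and a word $\rho$ in $k$ variables with constants in $A$, such that
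$$\rho\bigl(\theta_1(hg_1),\dots,\theta_k(hg_k)\bigr)=1\qquad\text{for all }h\in J.$$

Maurer and Rhodes [MR] proved that every function $\Phi\colon A^k\to A$ is given by a word $\omega$ with constants in $A$. Thus an identity
$$\theta_0(hg_0)=\Phi\bigl(\theta_1(hg_1),\dots,\theta_k(hg_k)\bigr)\qquad(h\in J) \tag{4.1}$$
gives a law, in which $\rho$ is the inverse of a new variable followed by $\omega$. We call such a law a *substitution*. When $\Phi$ is the identity map, we take $\omega$ to be a single variable.

We fix the following finite list of laws. In it, $i$ and $j$ range over the odd integers and $v$ ranges over $F$, so that each law is indexed by a standard subgroup. All but (L7) are substitutions.

**(L1)** $\theta(hg)=\theta(h)$ for $h\in Q$. Here $\theta$ is any of our tracks, and $g^{\pm1}$ is $\tau_1$, $\tau_2$, or a generator of a factor of $Q$ on which $\theta$ does not depend.

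**(L2)** $\mathsf{Sg}_1(1,i,0)=\mathsf{Sg}_1(1,i-1,0)$ and $\mathsf{Sg}_2(1,0,j)=\mathsf{Sg}_2(1,0,j-1)$.

**(L3)** $\mathsf{In}(1,i,0)=1$, $\ \mathsf{In}(v,0,0)=1$, and $\mathsf{Top}(v,0,0)=\mathsf{In}(v,1,0)$.

**(L4)** For each generator or inverse generator $e$ of $F$,
$$\mathsf{In}(ve,i,0)=\begin{cases}1&\text{if } i<0,\\ \mathsf{In}(v,i+2,0)&\text{if } i>0\text{ and }\mathsf{Top}(v,i,0)=e,\\ e^{-1}&\text{if } i=1\text{ and }\mathsf{Top}(v,i,0)\ne e,\\ \mathsf{In}(v,i-2,0)&\text{if } i>1\text{ and }\mathsf{Top}(v,i,0)\ne e.\end{cases}$$
The conditions on $i$ are read from $\mathsf{Sg}_1$ at $(v,i,0)$ and $(v,i-2,0)$.

**(L5)** $\mathsf{Cf}=1$ on $F\times1\times H$ and on $F\times H\times1$.

**(L6)** $\mathsf{Cf}(v,i,j)$ is a function of $\mathsf{Cf}$ at $(v,i-2,j-2)$, $(v,i,j-2)$ and $(v,i+2,j-2)$, of $\mathsf{In}$ at $(v,i,j)$, and of both sign tracks at $(v,i,j)$ and $(v,i-2,j-2)$. Indeed, the signs distinguish the cases $j<0$, $j=1$ and $j>1$, and they locate square $1$. We choose $\Phi$ to be identically $1$ when the argument for $\mathsf{Sg}_2(v,i,j)$ is $1$.

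**(L7)** The word $\omega$ of (L6), with the variable for $\mathsf{Sg}_2(v,i,j)$ replaced by the constant $1$. This is a law by the choice of $\Phi$.

**(L8)** $\mathsf{Acc}(h)$ is a function of $\mathsf{Cf}(h)$, for $h\in Q$.

### The group $\Gamma_0$

Let $N$ be the free product of $A$ with the free group on symbols $y_{gD},y'_{gD}$, for $gD\in Q/D$. The group $Q$ permutes these symbols and fixes $A$ pointwise. With $y=y_D$ and $y'=y'_D$, we have
$$V=N\rtimes Q=\langle\,A\times Q,\ y,y'\mid[y,D],\ [y',D]\,\rangle .$$
Since $D$ is a retract, two applications of Lemma 2.2 show that $V$ is shallow.

For each track $\theta$ take letters $x_\theta$ and $x'_\theta$, and let
$$U=\bigl(F(x_{\theta,h})\times F(x'_{\theta,h})\bigr)\rtimes Q ,$$
where $h$ ranges over $Q$ and $x_{\theta,h}=hx_\theta h^{-1}$. This is one of the shallow groups $L(Q,k)$ of Lemma 3.3.

Extend the action of $Q$ on $N$ to $U$ by
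$$x_{\theta,h}\colon\ y_{gD}\mapsto y_{gD}\,\theta(g^{-1}h),\qquad\quad x'_{\theta,h}\colon\ y'_{gD}\mapsto y'_{gD}\,\theta(g^{-1}h).$$
In each case $A$ and the symbols of the other kind are fixed. These formulas are well defined because tracks are left $D$-invariant. They are $Q$-equivariant, and the primed and unprimed automorphisms commute. Define
$$\Gamma_0=N\rtimes U.$$
We generate it by the generators of $U$, all elements of $A$, and $y,y'$.

For a word $\xi$ put $W(\xi)=y^{-1}\xi y\xi^{-1}$, and set
$$W_\theta(h)=W(x_{\theta,h}),\qquad W'_\theta(h)=y'^{-1}x'_{\theta,h}\,y'\,(x'_{\theta,h})^{-1}.$$
Both words have length $O(|h|)$ and represent $\theta(h)$.

### The scheme

The finite set $R_0$ consists of the commutators of elements of $A$ with generators of $U$, and the words $W_\theta(h)\theta(h)^{-1}$ for $h=1$, $(1,-1,0)$ and $(1,0,-1)$.

The homomorphisms of the scheme are the inclusions of $U$ and $V$, together with the maps $L(J,1)\to\Gamma_0$ that are the identity on $Q$ and express the following relations. First, for each track $\theta$,
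$$[x_{\theta,h},y']=[x'_{\theta,h},y]=[(x_\theta x'_\theta)_h,\ yy'^{-1}]=1\qquad(h\in Q). \tag{4.2}$$
Second, for each law in our list,
$$[\xi_h,y]=1\qquad(h\in J), \tag{4.3}$$
where $\xi$ is obtained from $\rho$ by substituting $x_{\theta_i,g_i}$ for the $i$th variable and $x_\alpha$ for each constant $\alpha$.

The relations (4.2) hold by inspection. The relations (4.3) hold because $\xi_h$ multiplies $y$ on the right by $\rho(\theta_1(hg_1),\dots,\theta_k(hg_k))=1$. Each of these relators has weight $O(|h|)$.

## 5. The snowflake recursion

All radii in this section refer to the scheme just defined.

**Lemma 5.1.** *For each track $\theta$ we have $W_\theta(h)\sim_{O(|h|)}W'_\theta(h)$. For each law in the list and each $h\in J$,*
$$\rho\bigl(W_{\theta_1}(hg_1),\dots,W_{\theta_k}(hg_k)\bigr)\sim_{O(|h|)}1, \tag{5.1}$$
*provided that each constant $\alpha$ in $\rho$ is replaced by $W_\alpha(h)$.*

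*Proof.* Throughout, $\sim$ means $\sim_{O(|h|)}$. Put $\eta=x_{\theta,h}$ and $\eta'=x'_{\theta,h}$. By (4.2) and the relations of $U$,
$$yy'^{-1}\ \sim\ \eta\eta'\,yy'^{-1}\,\eta'^{-1}\eta^{-1}\ \sim\ (\eta y\eta^{-1})(\eta'y'^{-1}\eta'^{-1})\ =\ y\,W_\theta(h)\,W'_\theta(h)^{-1}\,y'^{-1}.$$
This proves the first assertion.

An unprimed element $x_{\theta,hg}$, with $g$ bounded, commutes up to $\sim$ with $y'$ and with the primed elements that occur. By the first assertion, it therefore commutes up to $\sim$ with each of the words $W_{\theta_i}(hg_i)$ and $W_\alpha(h)$.

In the free group we have
$$W(\xi\eta)=W(\xi)\cdot\xi W(\eta)\xi^{-1}.$$
It follows that $W(\eta^{-1})\sim W(\eta)^{-1}$ and $W(\xi\eta^{\pm1})\sim W(\xi)W(\eta)^{\pm1}$, whenever $\eta$ is one of the unprimed elements above and $\xi$ is a bounded product of such elements and their inverses. Hence $W(\xi_h)$ is equivalent to the left side of (5.1). Finally, $W(\xi_h)\sim1$ by (4.3). ∎

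Define $\operatorname{cost}(\theta,h)$ to be the least $d$ such that
$$\alpha\,W_\theta(h)\ \sim_d\ \langle\alpha\,\theta(h)\rangle\qquad\text{for every }\alpha\in A.$$
Here $\langle\,\cdot\,\rangle$ denotes the single letter representing an element of $A$. Requiring this for every $\alpha$ is what prevents conjugators from accumulating.

**Lemma 5.2 (Snowflake step).** *For each substitution (4.1) in the list and each $h\in J$,*
$$\operatorname{cost}(\theta_0,hg_0)\ \le\ \max\bigl\{O(|h|),\ \operatorname{cost}(\theta_1,hg_1),\dots,\operatorname{cost}(\theta_k,hg_k)\bigr\}.$$
*Constant tracks have cost $O(|h|)$ at $h$, and (5.1) holds with the constants of $\rho$ left in place.*

*Proof.* Suppose first that (5.1) holds with the constants in place. Then $\alpha W_{\theta_0}(hg_0)$ is equivalent, at cost $O(|h|)$, to
$$\alpha\cdot\omega\bigl(W_{\theta_1}(hg_1),\dots,W_{\theta_k}(hg_k)\bigr).$$
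Let $d$ be the maximum in the statement. Read this word from left to right, keeping the part already read as a single letter $\beta\in A$.

A constant is absorbed by a relation of $A$. A factor $W=W_{\theta_i}(hg_i)$, with value $\gamma$, is absorbed by $\beta W\sim_d\langle\beta\gamma\rangle$. For a factor $W^{-1}$, multiply $\langle\beta\gamma^{-1}\rangle W\sim_d\beta$ on the right by $W^{-1}$. Each rewriting takes place at the start of the word, so (2.1) adds nothing to $d$. This proves the inequality.

The laws (L1) contain no constants, so the inequality holds for them. Applying it along a geodesic from $1$ to $h$, and using $R_0$, we get $\operatorname{cost}(\alpha,h)=O(|h|)$. We may therefore replace each $W_\alpha(h)$ in (5.1) by $\alpha$ at cost $O(|h|)$. The first two paragraphs now apply to every substitution. ∎

Left multiplication by $D$ does cost something. Since $\tau_1$ and $\tau_2$ commute with $y$ and $A$, we have $\alpha W_\theta(\delta h)\sim_{O(|h|)}\delta\,\alpha W_\theta(h)\,\delta^{-1}$ for $\delta=\tau_1^{\pm1},\tau_2^{\pm1}$. Hence
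$$\operatorname{cost}(\theta,\delta h)\le\max\{O(|h|),\ \operatorname{cost}(\theta,h)+1\}. \tag{5.2}$$
We shall use (5.2) only $O(|h|)$ times in succession.

**Proposition 5.3.** *For each of our tracks, $\operatorname{cost}(\theta,h)=O(|h|)$.*

*Proof.* By (L1), (5.2) and the description of $H$, it suffices to treat $h=(v,i,j)$ with $i,j$ odd or zero. By (L1), we may also move freely in any factor on which $\theta$ does not depend. The length of $h$ is comparable to $|v|+\log(2+|i|+|j|)$.

*Signs.* Let $a(i)$ be the cost of $\mathsf{Sg}_1$ at $(1,i,0)$, for any integer $i$. Law (L2) passes from an odd integer to its predecessor, and $c^{2k}=\tau c^k\tau^{-1}$. Thus Lemma 5.2 and (5.2) give
$$a(i)\le\max\{O(\log(2+|i|)),\ a(\lfloor i/2\rfloor)+1\}.$$
After $O(\log(2+|i|))$ halvings we reach $0$ or $-1$, where $R_0$ applies. This gives the bound for $\mathsf{Sg}_1$, and $\mathsf{Sg}_2$ is treated in the same way.

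*Input.* Let $b(n,m)$ be the greatest cost of $\mathsf{In}$ at $(v,i,0)$ with $|v|\le n$ and $i$ odd, $|i|\le m$. By (L3), $b(0,m)=O(\log(2+m))$. By (L1) and (L3), the cost of $\mathsf{Top}$ at $(v,i,0)$ is at most the maximum of $O(|v|+\log(2+|i|))$ and $b(|v|,1)$. Hence (L4) gives
$$b(n,m)\le\max\{O(n+\log(2+m)),\ b(n-1,m+2)\}.$$
It follows that $b(n,m)=O(n+\log(2+m))$. The case $i=0$ is covered by (L3). This gives the bounds for $\mathsf{In}$ and $\mathsf{Top}$.

*Computation.* If $i=0$ or $j=0$, use (L5). Suppose next that $i,j$ are odd and $j<0$. By (5.1) for (L6), $W_{\mathsf{Cf}}(h)$ is equivalent to $\omega$ evaluated on the appropriate words $W$. Replace each occurrence of $W_{\mathsf{Sg}_2}(h)$ by its value $1$. There are boundedly many occurrences, each preceded by a word of length $O(|h|)$, so this costs $O(|h|)$. By (5.1) for (L7), the resulting word is trivial at cost $O(|h|)$. Thus $\operatorname{cost}(\mathsf{Cf},h)=O(|h|)$.

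For odd $i$ and odd $j>0$, apply Lemma 5.2 to (L6) repeatedly, until the time coordinate is $-1$. Every cell encountered has the form $(v,i',j')$ with $|i'|\le|i|+j+1$ and $-1\le j'\le j$, so it has length $O(|h|)$. Lemma 5.2 takes a maximum, so the cost is $O(|h|)$ regardless of the number of generations.

*Acceptance.* Apply Lemma 5.2 to (L8). ∎

**Proposition 5.4.** *Null words of $\Gamma_0$ of length $n$ have radius $O(n)$.*

*Proof.* For a word $\gamma$ in the generators of $U$, let $\bar\gamma$ be the result of deleting all letters $x_\theta,x'_\theta$ and their inverses. Let $\nu$ be a letter in $A\cup\{y^{\pm1},y'^{\pm1}\}$. We claim that
$$\gamma\nu\gamma^{-1}\sim_{O(|\gamma|)}\bar\gamma\,\nu'\,\bar\gamma^{-1}$$
for some word $\nu'$ of length at most $2$ in these letters.

For $\nu\in A$ this follows from $R_0$. For $\nu=y$, process $\gamma$ from right to left, keeping the processed part in the form $g\,y\alpha\,g^{-1}$, with $g$ a word in $Q$ and $\alpha\in A$. A letter of $Q$ is absorbed into $g$. A letter $x_\theta'^{\pm1}$ disappears, by (4.2). A letter $x_\theta^{\pm1}$ changes $\alpha$ to $\theta(g^{-1})^{\pm1}\alpha$, by Proposition 5.3 and $R_0$. Every step costs $O(|\gamma|)$. The case $\nu=y'$ is the same, using the first part of Lemma 5.1, and the inverse letters follow by inversion.

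Now let $w$ be null of length $n$. It is freely equal to $\bigl(\prod_k\gamma_k\nu_k\gamma_k^{-1}\bigr)\gamma$, where $\gamma$ is the word formed by the $U$-letters of $w$ and the $\gamma_k$ are successive prefixes of $\gamma$. Apply the claim to the factors from left to right. The processed product telescopes and always has reduced length $O(n)$. Thus $w\sim_{O(n)}w_1\gamma$, where $w_1$ is a word of length $O(n)$ in the generators of $V$.

Projecting to $U$ shows that $\gamma$ is null in $U$. Hence $w_1$ is null in $V$. Both are relators of weight $O(n)$, unless they are empty. ∎

## 6. Proof of Theorem A

If $\Lambda\le G$ with $G$ finitely presented, translate words of $\Lambda$ into words of $G$ and apply Lemma 2.4. This gives a machine with $\log T\preccurlyeq\operatorname{IDiam}_G$. For the converse we continue with the notation above and put
$$f(n)=n+\lceil\log T_M(n)\rceil .$$
We must embed $\Lambda$ without distortion in a finitely presented group with $\operatorname{IDiam}\preccurlyeq f$.

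### The group of accepting cells

Let $\mathcal S=\{h\in Q\mid\mathsf{Acc}(h)=1\}$.

**Proposition 6.1.** *The group $L_{\mathcal S}=\langle\,Q,b,z\mid[b_h,z]=1\ (h\in\mathcal S)\,\rangle$ is shallow.*

*Proof.* Write $x=x_{\mathsf{Acc}}$ and $\mathbf X=\langle x_h\mid h\in Q\rangle\le\Gamma_0$. Form two HNN extensions:
$$\Gamma_1=\langle\,\Gamma_0,t\mid[x_h,t]=1\ (h\in Q)\,\rangle,\qquad \Gamma_2=\langle\,\Gamma_1,a\mid[z_h,a]=1\ (h\in Q)\,\rangle,$$
where $z=yty^{-1}$. Put $b=xax^{-1}$. We show that $Q$, $b$ and $z$ generate an undistorted copy of $L_{\mathcal S}$, and then that $\Gamma_2$ is shallow.

*The subgroup.* Comparing presentations gives $\Gamma_2=R\rtimes\Gamma_0$, where $R$ is a right-angled Artin group. Its generators are
$$t_{\gamma\mathbf X}=\gamma t\gamma^{-1}\quad\text{and}\quad a_\gamma=\gamma a\gamma^{-1}\qquad(\gamma\in\Gamma_0),$$
and its defining relations say that $a_\gamma$ commutes with $t_{\gamma hy\mathbf X}$ for $h\in Q$. In this notation, $z_g=t_{gy\mathbf X}$ and $b_u=a_{ux}$.

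Let $\pi\colon\Gamma_0\to Q$ be the natural retraction. It kills $\mathbf X$, so the generators $z_g$ and $b_u$, for $g,u\in Q$, are all distinct. They are adjacent exactly when $gy\mathbf X=uxhy\mathbf X$ for some $h\in Q$. Applying $\pi$ forces $h=u^{-1}g$, and the condition becomes $y^{-1}x_ky\in\mathbf X$ with $k=g^{-1}u$. Now
$$y^{-1}x_ky=\mathsf{Acc}(k)\,x_k\qquad\text{and}\qquad A\cap\mathbf X=1.$$
So $z_g$ and $b_u$ are adjacent exactly when $g^{-1}u\in\mathcal S$. They span a full subgraph, and hence generate a right-angled Artin group $R'$ that is a retract of $R$. Thus $\langle Q,b,z\rangle=R'\rtimes Q=L_{\mathcal S}$.

*Distortion.* Let a word $w$ of length $n$ represent an element of $L_{\mathcal S}$. Let $\gamma_k$ be the product of the $\Gamma_0$-letters among its first $k$ letters. Then $w=r\gamma_n$, where $\gamma_n\in Q$ and $r\in R'$ is a product of generators $t_{\gamma_k\mathbf X}^{\pm1}$ and $a_{\gamma_k}^{\pm1}$, in order of increasing $k$.

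Apply the retraction $R\to R'$. It fixes $r$ and deletes some factors. Each surviving factor is $z_g^{\pm1}$ or $b_g^{\pm1}$ with $g=\pi(\gamma_k)$. Consequently the element is represented by a word obtained from $w$ by keeping the $Q$-letters, replacing some letters $t,a$ by $z,b$, and deleting everything else. Its length in $L_{\mathcal S}$ is at most $n$.

*Radius.* Add to the scheme for $\Gamma_0$ the two maps from $L(Q,1)$ that express $[x_h,t]=1$ and $[z_h,a]=1$. We apply Lemma 2.1 first to $\Gamma_1$ and then to $\Gamma_2$, starting from Proposition 5.4. In both cases the base is a retract, so only condition (3) is in question.

An element $\beta\in\mathbf X$ is represented by a word $u$ in $Q$ and $x$ of length at most $|\beta|$, because $\langle Q,x\rangle$ is a retract of $\Gamma_0$. Freely,
$$u=\Bigl(\prod_k h_kx^{\pm1}h_k^{-1}\Bigr)h,$$
where $h$ is a null word in $Q$ and the $h_k$ are successive prefixes of $h$. Move $t$ across the factors one at a time. The partial products have reduced length $O(|\beta|)$, so $tu\sim_{O(|\beta|)}ut$.

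The same argument applies to $a$ and $\beta\in\langle z_h\mid h\in Q\rangle$. A short word in $Q$ and $z$ for $\beta$ exists by the distortion estimate and the retraction of $L_{\mathcal S}$ that kills $b$.

Thus null words of $\Gamma_2$ have linear radius. By Proposition 3.2, $\Gamma_2$ is shallow, and so is its undistorted subgroup $L_{\mathcal S}$. ∎

### The embedding

Put $B=Q*\langle b\rangle$ and $P=\langle b_h\mid h\in\mathcal S\rangle$. Then $L_{\mathcal S}=\langle B,z\mid[z,P]\rangle$. By Lemma 2.3, the double $L=B*_PB$ is an undistorted subgroup of $L_{\mathcal S}$. Hence $L$ is shallow.

Let $v\mapsto\bar v$ be the quotient map $F\to\Lambda$, and let
$$\Gamma_3=\langle\,F\times\Lambda,\ s\mid svs^{-1}=v\bar v\ \ (v\in F)\,\rangle .$$
This is one of the groups of Lemma 3.1, with $F$ as both the ambient group and the undistorted subgroup. In particular, $\Lambda$ is undistorted in $\Gamma_3$.

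Define $\psi\colon L\to\Gamma_3$ as follows. On the first copy of $B$, project $Q$ to $F$ and send $b$ to $s$. On the second copy, kill $Q$ and send $b$ to $s$. If $h\in\mathcal S$ has $F$-coordinate $v$, then $M$ accepts $v^{-1}$, so $\bar v=1$ and $vsv^{-1}=s$. The two definitions therefore agree on $P$.

Consider the scheme for $\Gamma_3$ consisting of its basic relators and $\psi$. Let $v$ be a reduced word of length at most $n$ with $\bar v=1$. The machine accepts $v^{-1}$ within $T_M(n)$ steps. So there is an element $h=(v,i,j)\in\mathcal S$ with $|i|,j\le2T_M(n)+1$, and $|h|=O(f(n))$.

Equating the two copies of $b_h$ gives a null word of $L$ of length $O(f(n))$. Its image under $\psi$ is $vsv^{-1}s^{-1}$. Together with (3.1), this gives
$$v\ \sim_{O(f(n))}\ svs^{-1}\ \sim_{O(n)}\ v\bar v .$$
Hence the word $\bar v$ has radius $O(f(n))$.

By Lemma 3.1, all null words of $\Gamma_3$ of length $n$ have radius $O_f(n)$. By Proposition 3.2, $\Gamma_3$ is an undistorted subgroup of a finitely presented group $G$ with $\operatorname{IDiam}_G\preccurlyeq f$. This group contains $\Lambda$ without distortion, and $f\simeq\log T_M$. ∎

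## 7. Isodiametric spectra

Let $F$ now be any finitely generated free group. For a set $S\subset F$ of reduced words, put
$$\Lambda_S=\langle\,F,a,b\mid r_v\ (v\in S)\,\rangle,\qquad r_v=[vav^{-1},b].$$

**Lemma 7.1.** *The word $r_v$ is null in $\Lambda_S$ if and only if $v\in S$. If a deterministic machine $M$ accepts $S$, then the null words of $\Lambda_S$ are accepted by a deterministic machine $M'$ with $\log T_{M'}\preccurlyeq\log T_M$.*

*Proof.* The group $\Lambda_S$ is an HNN extension of $F*\langle a\rangle$. Its stable letter $b$ centralises the subgroup generated by the elements $vav^{-1}$ with $v\in S$. The conjugates $vav^{-1}$, for $v\in F$, form a free basis of the normal closure of $a$. The first assertion follows from Britton's lemma.

To reduce a word of length $n$, delete the two letters $b^{\pm1}$ of a pinch, and repeat. A pinch is recognised by rewriting its interior in this basis, which involves only elements $v$ with $|v|\le n$.

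For $k=1,2,\dots$, let $M'$ list the words of length at most $n$ that $M$ accepts within $2^k$ steps, and attempt the reduction using that list. Only null words are accepted. Every null word of length $n$ is accepted by the first stage with $2^k\ge T_M(n)$. The total time is polynomial in $2^nT_M(n)$. ∎

*Proof of Corollary B.* An accepting machine with an exponential time bound can be clocked so that it always halts. The first two assertions therefore follow from Theorem A.

By padding, there is an EXPTIME-complete language $S$ that is decidable in time $2^{O(n)}$. Regard it as a set of positive words in $F$. By Lemma 7.1 and Theorem A, $\Lambda_S$ embeds in a finitely presented group with linear isodiametric function. The word problem of that group lies in EXPTIME, and $v\mapsto r_v$ reduces $S$ to it. ∎

### Proof of Theorem C

Every isodiametric function has the stated form, by Lemma 2.4. Conversely, let $M$ be a deterministic machine. Let $F$ be free on its input alphabet and one further letter $p$. Take a standard enumeration $M_1,M_2,\dots$ of the deterministic machines whose inputs are words in the generators of $F*\langle a,b\rangle$ and their inverses.

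Define $S$ to consist of the words $v=wp^e$, with $w$ an input word for $M$ and $e\ge1$, such that:

- $M$ accepts $w$, say in $t$ steps; and
- $M_e$ does not accept $r_v$ within $t$ steps.

*The upper bound.* A word $wp^e\in S$ can be accepted in time polynomial in $t+|w|+e$. By Lemma 7.1 and Theorem A, $\Lambda_S$ embeds in a finitely presented group $G$ with $\operatorname{IDiam}_G\preccurlyeq\log T_M$.

*The lower bound.* By Lemma 2.4, some machine $M_e$ accepts exactly the null words of $\Lambda_S$ and satisfies $\log T_{M_e}\preccurlyeq\operatorname{IDiam}_G$. Fix this $e$. Suppose that $M$ accepts $w$ in $t$ steps, and put $v=wp^e$.

If $M_e$ accepted $r_v$ within $t$ steps, then $r_v$ would be null while $v\notin S$. This contradicts Lemma 7.1. Hence $v\in S$. It follows that $r_v$ is null, so $M_e$ does accept it, and takes more than $t$ steps to do so.

Since $|r_v|\le4(|w|+e)+4$, we obtain
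$$T_M(n)\le T_{M_e}(4n+4e+4)\qquad\text{for all }n.$$
Thus $\log T_M\preccurlyeq\operatorname{IDiam}_G$, and the two functions are equivalent. ∎

### Proof of Corollary D

Suppose that a rational $\alpha_m$ with $|\alpha_m-\alpha|\le2^{-m}$ can be computed in time $2^{2^{C2^m}}$. Construct a machine as follows. On an input of large length $n$, it takes the greatest $m$ with $C2^m\le\log n$ and computes $\alpha_m$. This takes time $2^{O(n)}$, and $|\alpha_m-\alpha|\le2C/\log n$. The integer
$$N=2^{\lfloor\alpha_m\lfloor\log n\rfloor\rfloor}$$
is therefore within a bounded factor of $n^\alpha$. The machine counts to $2^N$ and accepts. Since $\alpha\ge1$, we have $\log T_M\simeq x^\alpha$, and $\alpha\in\mathrm{ID}$ by Theorem C.

Conversely, let $\alpha\in\mathrm{ID}$. We may assume that $\alpha>1$. By Theorem C, there are a machine $M$ and an integer $C\ge2$ such that
$$n^\alpha/C\le\log T_M(n)\le Cn^\alpha\qquad\text{for all large }n.$$
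Fix an integer $\beta>\alpha$. Running $M$ for $2^{Cn^\beta}$ steps on each input of length at most $n$ computes $T_M(n)$, in time $2^{O(n^\beta)}$. The ratio $\log\log T_M(n)/\log n$ is within $\log C/\log n$ of $\alpha$. Taking $\log n$ to be a sufficiently large fixed multiple of $2^m$, we obtain a rational within $2^{-m}$ of $\alpha$ in time $2^{2^{O(2^m)}}$.

Finally, a real algebraic number can be approximated to within $2^{-m}$ in time polynomial in $m$, by bisection. ∎
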